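\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\Mbar}{\overline M}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Id}{Id}

\begin{document}

\title{The Caustic of the Quantum Cohomology of Grassmannians and
  Convergence in Higher Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  We prove that the big quantum cohomology of a Grassmannian, and more
  generally of a Hermitian symmetric space of compact type, is
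  semisimple at every point of the domain of convergence of its genus
  zero potential. For $\Gr(k,n)$ with $n$ a power of an odd prime, the
  same holds on every analytic continuation.

  We deduce that the Gromov--Witten potentials of these spaces converge,
  in all genera, on the whole genus zero domain.
\end{abstract}

\section{Introduction}

\subsection{Semisimplicity}

The big quantum cohomology of a variety $X$ is a family of commutative
algebras, parameterized by the domain of convergence $\Omega$ of the
genus zero Gromov--Witten potential. Dubrovin \cite{Du98} asked for
which $X$ it is semisimple. For a homogeneous space $G/P$, the question
has been answered at a \emph{general} point: Li, Liu, Yu and Zhang
\cite{LLYZ} recently proved convergence and generic semisimplicity.

This leaves the problem of finding the points where semisimplicity
fails. They form the \emph{caustic}. Much is known on the small locus
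$H^2(X) \subset \Omega$, where the product can be computed. There the
algebra is semisimple if $X$ is cominuscule \cite{CMP}, and it is not
for the isotropic Grassmannian $IG(2,6)$ \cite{CP}. Away from the small
locus, the structure constants are power series known only through
recursions. The projective plane has been studied through the resulting
ordinary differential equation \cite{Gu, GTX}. As far as we know, the
caustic has not been determined in the literature for any Grassmannian
of dimension greater than two.

For Grassmannians one cannot hope to show that the canonical coordinates
are distinct, because for most of them these coincide already on the
small locus \cite{Co16}. Such coincidences are harmless at semisimple
points, by the theory of Cotti, Dubrovin and Guzzetti \cite{CDG20}. The
question is whether other coincidences occur.

In Theorem~\ref{thm:main} we show that they do not: the caustic in
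$\Omega$ is empty for every Hermitian symmetric space of compact type.
This includes all Grassmannians, quadrics, Lagrangian and maximal
orthogonal Grassmannians, two exceptional spaces, and their products.

The proof uses equivariant quantum cohomology. If the equivariant
parameter is taken proportional to the loop parameter $z$, the quantum
connection changes while the quantum product, which is its leading term,
does not. For one value of the ratio, the connection splits into rank
one pieces over the small locus. In the case of projective spaces, this
special value was found by Cotti and Varchenko \cite[Section~12]{CV}. We
show that the splitting propagates as far as the equivariant theory
converges. Equivariant convergence is known near the large radius limit
\cite{Ir26, LLYZ}. We need it on all of $\Omega$, and obtain it by
bounding equivariant invariants by ordinary ones.

\subsection{Higher genus}

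Di~Francesco and Itzykson \cite{DI} predicted that the exponential
growth rate of the number of plane curves does not depend on the genus;
see \cite{Zi} for related conjectures. The asymptotics for $\PP^2$ in
all genera were recently obtained by Guo, Tian and Xu \cite{GTX}. For
other homogeneous spaces, the higher genus potentials are known to
converge on some neighborhood of the large radius limit
\cite{CI, Ir26, LLYZ}.

The obstacle to comparing their domains with $\Omega$ is that Givental's
formula can be singular along the caustic. Our result removes it, and in
Theorem~\ref{thm:genus} we conclude that, for a Hermitian symmetric
space, the potentials of all genera converge on $\Omega$. Thus the
exponential growth in any genus is bounded by that in genus zero. We do
not prove the opposite bound.

\subsection{Analytic continuation}

The Frobenius manifold can be continued analytically beyond $\Omega$,
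where our estimate is no longer available. In
Theorem~\ref{thm:congruence} we give an arithmetic criterion that
applies there: a Frobenius manifold has empty caustic if its Stokes
matrix is congruent to the identity modulo an odd prime. By
Theorem~\ref{thm:prime}, this covers every analytic continuation of the
quantum cohomology of $\Gr(k,n)$ when $n$ is a power of an odd prime.
For other $n$ we make no claim outside of $\Omega$.

\subsection*{Plan of the paper}

Section~\ref{sec:qh} fixes notation and states Theorem~\ref{thm:main}.
We bound the equivariant invariants in Section~\ref{sec:bound} and
choose the equivariant parameter in Section~\ref{sec:parameter}. The
proof is completed in Section~\ref{sec:split}, and higher genus is
treated in Section~\ref{sec:genus}. Section~\ref{sec:cont}, on analytic
continuation, is independent of Section~\ref{sec:domain}. It ends with
two examples concerning our hypotheses.

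\section{Quantum cohomology}
\label{sec:qh}

\subsection{Frobenius manifolds}

All Frobenius manifolds \cite{Du96} in this paper are complex,
connected, and have an Euler field. We write $N$ for the dimension,
$\eta$ for the metric, $\star$ for the product and $E$ for the Euler
field, with $\mathcal L_E \eta = (2-\delta)\eta$. The operator
$U = E\star$ is self-adjoint. The grading operator
$\mu = 1 - \delta/2 - \nabla^\eta E$ is flat and skew-adjoint.

\begin{definition}
  A point is \emph{semisimple} if its tangent algebra is isomorphic to
  $\CC^N$, or equivalently, if the operators of multiplication are
  simultaneously diagonalizable. The \emph{caustic} is the set of all
  other points. A point is \emph{tame} if $U$ has $N$ distinct
  eigenvalues.
\end{definition}

Near a semisimple point, the eigenvalues $u_1, \dotsc, u_N$ of $U$ are
local coordinates and the $\partial/\partial u_i$ are the idempotents.
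So if there is a semisimple point, the tame points form the complement
of a proper analytic subset.

\subsection{Homogeneous spaces}

Let $X = G/P$, where $G$ is semisimple and simply connected. Let $T$ be
a maximal torus of $P$, and let $W^P$ be the set of minimal length coset
representatives in the Weyl group. The Schubert classes
$\sigma_w \in H^{2\ell(w)}(X)$, $w \in W^P$, form a basis of
$H = H^*(X,\CC)$. For $t = \sum t_w \sigma_w$, let $t^{(2)}$ be the
component in $H^2$ and $t'$ the component in $H^{\ge 4}$. The genus $g$
potential is
\begin{equation*}
  F_g = \sum_{d \neq 0} \sum_{m \ge 0}
  \frac{e^{(t^{(2)}, d)}}{m!} \langle t', \dotsc, t' \rangle_{g,m,d}.
\end{equation*}
It is a power series in the variables $q_w = e^{t_w}$ for $\ell(w) = 1$
and $t_w$ for $\ell(w) \ge 2$. Since $X$ is Fano, the coefficient of
each monomial in $t'$ is a polynomial in $q$. The space
$\Mbar_{0,m}(X,d)$ is a compact complex orbifold of the expected
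dimension, and genus zero invariants of Schubert classes are
nonnegative \cite{FP}.

\begin{definition}
  The \emph{domain of convergence} $\Omega \subset H$ consists of those
  $t$ for which $(q,t')$ is an interior point of the set where the
  series $F_0$ converges absolutely.
\end{definition}

The series $F_0$ converges near $(q,t') = 0$ by
\cite[Theorem~1.2]{LLYZ}; for the spaces considered below this is also a
consequence of \cite{Co21}. It is quasi-homogeneous, and the $q_w$ have
positive degrees. Hence $\Omega$ contains $H^0 \oplus H^2$. Scaling $t'$
to zero shows that $\Omega$ is contractible. The function
$\frac 16 \int_X t^3 + F_0$ makes $\Omega$ into a Frobenius manifold with
Euler field
\begin{equation*}
  E = c_1(X) + \sum_w (1 - \ell(w))\, t_w \partial_w,
\end{equation*}
where we identify $\sigma_w$ with $\partial_w = \partial/\partial t_w$.

For simple $G$, the space $G/P$ is \emph{cominuscule} if $P$ is the
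maximal parabolic subgroup belonging to a simple root which has
coefficient one in the highest root. The Hermitian symmetric spaces of
compact type are the products of cominuscule spaces, and we always
present them in this way. Our main result is the following.

\begin{theorem}
  \label{thm:main}
  Let $X$ be a Hermitian symmetric space of compact type. Then the
  algebra $(H, \star_t)$ is semisimple for every $t \in \Omega$.
\end{theorem}

We will use the case $t \in H^0 \oplus H^2$ as an input. For cominuscule
$X$ it is a theorem of Chaput, Manivel and Perrin \cite{CMP}, and it
extends to products by the K\"unneth formula.

\subsection{The equivariant product}

Let $\xi$ be an element of the real span of the cocharacters of $T$. We
specialize $T$-equivariant cohomology along the map
$H_T^*(\mathrm{pt}) \to \CC[\lambda]$ which sends a character $\chi$ to
$\chi(\xi)\lambda$. The equivariant Schubert classes $\sigma_w^T$ are
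then a basis over $\CC[\lambda]$, and the matrix of the equivariant
Poincar\'e pairing is invertible over $\CC[\lambda]$.

Let $C_w(t,\lambda)$ be the matrix, in this basis, of equivariant
quantum multiplication by $\sigma_w^T$ at the point $\sum t_v\sigma_v^T$
(see \cite{Gi96}). It is a formal power series in $q$, $t'$ and
$\lambda$, and $C_w(t,0) = \sigma_w \star_t$. For a vector field
$Y = \sum Y_w \partial_w$ we put $C_Y = \sum Y_w C_w$. Let $L$ be the
diagonal matrix with entries $\ell(w)$. The WDVV equations, the symmetry
of the invariants and the dimension constraint give
\begin{equation}
  \label{eq:identities}
  \begin{gathered}
    {}[C_v, C_w] = 0, \qquad \partial_v C_w = \partial_w C_v, \\
    (E + \lambda\partial_\lambda) C_w + [L, C_w] = \ell(w) C_w.
  \end{gathered}
\end{equation}

\section{The domain of convergence}
\label{sec:domain}

In this section $X$ is a Hermitian symmetric space of compact type, and
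$K \subset G$ is a maximal compact subgroup containing the compact torus
of $T$.

\subsection{A bound for equivariant invariants}
\label{sec:bound}

We need a few facts about positive forms; see
\cite[Chapter~III, \S 1]{De}. A real $(k,k)$-form is \emph{strongly
positive} if at each point it is a nonnegative combination of forms
$i\alpha_1 \wedge \bar\alpha_1 \wedge \dotsb \wedge i\alpha_k \wedge
\bar\alpha_k$ with $\alpha_j$ of type $(1,0)$. This property is
preserved by products and by holomorphic pull-backs. At each point these
forms make up a closed convex cone with nonempty interior. If $\omega$
is a K\"ahler form, then $\omega^k$ lies in the interior, because the
average of an interior point over the unitary group is a positive
multiple of $\omega^k$.

We write $|\theta| \le A$ if both $A + \theta$ and $A - \theta$ are
strongly positive. Such inequalities can be multiplied, since
\begin{equation}
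  \label{eq:product}
  2(AA' \pm \theta\theta')
  = (A + \theta)(A' \pm \theta') + (A - \theta)(A' \mp \theta').
\end{equation}

The positivity in the next lemma is classical; compare \cite{Ko}.

\begin{lemma}
  \label{lem:forms}
  The class $\sigma_w^T$ is represented by an equivariantly closed form
  $\sum_{j=0}^{\ell(w)} \lambda^j \theta_{w,j}$, where $\theta_{w,j}$ is
  real of type $(\ell(w) - j, \ell(w) - j)$ and $\theta_{w,0}$ is
  strongly positive.
\end{lemma}
\begin{proof}
  As an algebra over $H_T^*(\mathrm{pt},\RR)$, the ring $H_T^*(X,\RR)$
  is generated by the equivariant Chern classes of the homogeneous
  bundles attached to representations of the Levi subgroup. Give these
  bundles $K$-invariant Hermitian metrics. The equivariant curvature of
  a Chern connection is the sum of a $(1,1)$-form and $\lambda$ times a
  $0$-form \cite[Section~7.1]{BGV}. Writing $\sigma_w^T$ as a
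  homogeneous polynomial in $\lambda$ and these Chern classes, we get a
  real representative with the stated types, in which $\theta_{w,0}$ is
  $K$-invariant.

  Now average over $K$ the current of integration along the Schubert
  variety of class $\sigma_w$. The result is an invariant current on a
  homogeneous space, hence a smooth form. It is strongly positive and
  represents $\sigma_w$. Invariant forms on a compact symmetric space
  are harmonic, so it equals $\theta_{w,0}$.
\end{proof}

For $f = \sum f_j \lambda^j$, let $\|f\|_r = \sum |f_j| r^j$.

\begin{lemma}
  \label{lem:bound}
  There is a nonnegative combination $b$ of Schubert classes, depending
  only on $X$ and $\xi$, such that
  \begin{equation*}
    \bigl\| \langle \sigma_{w_1}^T, \dotsc, \sigma_{w_m}^T
    \rangle^T_{0,m,d} \bigr\|_r
    \le \langle \sigma_{w_1} + rb, \dotsc, \sigma_{w_m} + rb
    \rangle_{0,m,d}
  \end{equation*}
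  for all $0 < r \le 1$ and all $m, d, w_1, \dotsc, w_m$.
\end{lemma}
\begin{proof}
  Fix a K\"ahler form $\omega$. As $X$ is compact, there is a constant
  $\kappa$ such that $|\theta_{w,j}| \le A_{w,j}$ for all $w$ and $j$,
  where
  \begin{equation*}
    A_{w,0} = \theta_{w,0}, \qquad
    A_{w,j} = \kappa\, \omega^{\ell(w) - j} \quad (j \ge 1).
  \end{equation*}
  Put $b = \kappa \sum_{k=0}^{\dim X} [\omega]^k$. The equivariant
  invariant equals
  \begin{equation*}
    \sum_{j_1, \dotsc, j_m} \lambda^{j_1 + \dotsb + j_m}
    \int_{\Mbar_{0,m}(X,d)} \prod_{i=1}^m \mathrm{ev}_i^*\,
    \theta_{w_i,j_i}.
  \end{equation*}
  By \eqref{eq:product}, the absolute value of each integral is at most
  the integral of $\prod_i \mathrm{ev}_i^* A_{w_i,j_i}$. The $A_{w,j}$
  are closed, so the latter is an ordinary Gromov--Witten invariant. The
  claim follows because $\sigma_w + rb - \sum_j r^j [A_{w,j}]$ is a
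  nonnegative combination of Schubert classes.
\end{proof}

\begin{proposition}
  \label{prop:convergence}
  The series $C_w(t,\lambda)$ converge to holomorphic functions on a
  neighborhood of $\Omega \times \{0\}$ in $H \times \CC$.
\end{proposition}
\begin{proof}
  Let $t \in \Omega$. Choose a real point $\tau \in \Omega$ with
  $\tau_w > \operatorname{Re} t_w$ for $\ell(w) = 1$ and
  $\tau_w > |t_w|$ for $\ell(w) \ge 2$, and let
  $a = \sum_{\ell(w) \ge 2} \tau_w$. Up to a polynomial term of degree
  $d = 0$, the entries of the $C_w$ are $\CC[\lambda]$-linear
  combinations of the series
  \begin{equation*}
    \sum_{d \neq 0} \sum_{m \ge 0} \frac{q^d}{m!}
    \langle \sigma_u^T, \sigma_v^T, \sigma_w^T, t', \dotsc, t'
    \rangle^T_{0,m+3,d},
  \end{equation*}
  in which $t'$ is lifted using the equivariant Schubert basis. By
  Lemma~\ref{lem:bound}, the sum of the absolute values of all monomials
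  of this series, evaluated at $(\tau, r)$, is at most
  \begin{equation*}
    \sum_{d \neq 0} \sum_{m \ge 0} \frac{e^{(\tau^{(2)},d)}}{m!}
    \langle \sigma_u + rb, \sigma_v + rb, \sigma_w + rb,
    \tau' + rab, \dotsc, \tau' + rab \rangle_{0,m+3,d}.
  \end{equation*}
  All terms of its multilinear expansion are nonnegative, so we may
  rearrange them. By the divisor and fundamental class axioms, the sum
  is a third derivative of $F_0$ at $\tau + rab$. This point lies in
  $\Omega$ for small $r$, and then the sum is finite.
\end{proof}

\subsection{Choice of the equivariant parameter}
\label{sec:parameter}

\begin{lemma}
  \label{lem:parameter}
  One can choose $\xi$ such that $C_E(t,\lambda) = U(t) + \lambda L$ for
  all $t \in H^0 \oplus H^2$.
\end{lemma}
\begin{proof}
  At such a point $E$ is the sum of $c_1(X)$ and a multiple of the unit.
  Let $\sigma$ be a Schubert divisor, with simple root $\alpha$ and
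  fundamental weight $\varpi$. By the equivariant quantum Chevalley
  formula of Mihalcea \cite{Mi}, the matrix of small equivariant quantum
  multiplication by $\sigma^T$ is the non-equivariant one plus a
  diagonal matrix. With a suitable sign convention, the diagonal entries
  are $\sigma^T|_w = \varpi - w\varpi$.

  Suppose first that $X$ is cominuscule, so that $c_1(X) = e\sigma$ for
  some $e > 0$. Let $(\,,)$ be an invariant inner product, and let
  $\rho$ be half the sum of the positive roots. Then
  \begin{equation*}
    (\varpi - w\varpi, \rho) = (\varpi, \rho - w^{-1}\rho)
    = \sum_{\beta > 0,\ w\beta < 0} (\varpi, \beta).
  \end{equation*}
  For $w \in W^P$, none of the $\ell(w)$ roots in this sum is a root of
  the Levi subgroup. Each of them therefore contains $\alpha$ with
  coefficient exactly one, and the sum is $\ell(w)(\varpi,\alpha)$. So
  we define $\xi$ by
  \begin{equation*}
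    \chi(\xi) = \frac{(\chi,\rho)}{e\,(\varpi,\alpha)}.
  \end{equation*}
  For a product, we take the sum of these elements over the factors.
\end{proof}

\subsection{Propagation of a splitting}
\label{sec:split}

The next lemma is a general statement about flat connections. It is
essential that the coefficients converge in $z$.

\begin{lemma}
  \label{lem:split}
  Let $B$ be a polydisc with coordinates $t_w$, and let
  \begin{equation*}
    \nabla = \dd + \frac 1z \sum_w C_w(t,z)\, \dd t_w
    - A(t,z) \frac{\dd z}{z^2}
  \end{equation*}
  be a flat connection, where $C_w$ and $A$ are holomorphic
  $N \times N$ matrices on $B \times \{|z| < \epsilon\}$. Assume that at
  some point $t^0 \in B$,
  \begin{itemize}
  \item a linear combination of the $C_w(t^0,0)$ has distinct
    eigenvalues, and
  \item the matrix $A_0 = A(t^0,z)$ does not depend on $z$.
  \end{itemize}
  Then the $C_w(t,0)$ are simultaneously diagonalizable for every
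  $t \in B$.
\end{lemma}
\begin{proof}
  Let $Y$ be a constant vector field such that $C_Y(t^0,0)$ has distinct
  eigenvalues, and let $\pi_1, \dotsc, \pi_N$ be the spectral projectors
  of this matrix.

  We begin with the usual formal decomposition over
  $\mathcal R = \CC[\![t - t^0]\!]$. By Hensel's lemma, $C_Y(t,0)$ can
  be diagonalized over $\mathcal R$, and the differences of its
  eigenvalues are units. A gauge transformation $1 + z^k Q$ with
  $k \ge 1$ changes the matrix of $z\nabla_Y$ by
  $z^k [C_Y(t,0), Q] + O(z^{k+1})$. By induction on $k$, we find a basis
  of $\mathcal R[\![z]\!]^N$ in which the matrix $\tilde C_Y$ of
  $z\nabla_Y$ is diagonal.

  In this basis, let $Z$ be the off-diagonal part of the matrix of one
  of the operators $\nabla_w$ or $\nabla_{\partial_z}$. Flatness gives
  $z\,\partial_Y Z + [\tilde C_Y, Z] = 0$. The lowest coefficient of $Z$
  in $z$ thus commutes with $\tilde C_Y(t,0)$, which forces $Z = 0$.
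  Therefore the projectors $\hat\Pi_i$ onto the basis vectors are flat.
  In the original basis they are matrices over $\mathcal R[\![z]\!]$
  with $\hat\Pi_i(t^0,0) = \pi_i$ and
  \begin{equation}
    \label{eq:flatproj}
    z\,\partial_w \hat\Pi_i = -[C_w, \hat\Pi_i], \qquad
    z^2 \partial_z \hat\Pi_i = [A, \hat\Pi_i].
  \end{equation}

  The second equation at $(t^0,0)$ shows that $A_0 = \sum a_j \pi_j$ for
  some numbers $a_j$. In a basis adapted to the $\pi_j$, each entry
  $f(z)$ of $\hat\Pi_i(t^0,z)$ hence satisfies an equation
  $z^2 f' = (a_j - a_k) f$. A power series solution is zero if
  $a_j \neq a_k$, and is constant otherwise. We conclude that
  \begin{equation}
    \label{eq:initial}
    \hat\Pi_i(t^0,z) = \pi_i.
  \end{equation}

  Next, for each fixed $z$ with $0 < |z| < \epsilon$, let $\Pi_i(t,z)$
  be the solution on $B$ of
  \begin{equation}
    \label{eq:transport}
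    z\,\partial_w \Pi_i = -[C_w, \Pi_i], \qquad \Pi_i(t^0,z) = \pi_i.
  \end{equation}
  It exists since $\nabla$ is flat and $B$ is simply connected, and it
  is holomorphic on $B \times \{0 < |z| < \epsilon\}$. The relations
  $\Pi_i\Pi_j = \delta_{ij}\Pi_i$ and $\operatorname{tr} \Pi_i = 1$ are
  preserved by parallel transport.

  Equation \eqref{eq:transport} determines the Taylor coefficients of
  $\Pi_i$ at $t^0$ recursively, as meromorphic functions on
  $|z| < \epsilon$. By \eqref{eq:flatproj} and \eqref{eq:initial}, the
  coefficients of $\hat\Pi_i$ obey the same recursion with the same
  initial value. So the Taylor coefficients of $\Pi_i$ have no pole at
  $z = 0$. In the Laurent expansion of $\Pi_i$ in $z$, the coefficients
  of negative powers are therefore holomorphic functions on $B$ with
  vanishing Taylor series at $t^0$. They vanish identically.

  Thus $\Pi_i$ extends holomorphically to $z = 0$. The $\Pi_i(t,0)$ are
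  $N$ projectors of rank one with pairwise products zero. By
  \eqref{eq:transport}, they commute with all $C_w(t,0)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Choose $\xi$ as in Lemma~\ref{lem:parameter}, set $\lambda = z$, and
  define
  \begin{equation*}
    \nabla_w = \partial_w + \frac 1z C_w(t,z), \qquad
    \nabla_{z\partial_z} = z\partial_z + L - \frac 1z C_E(t,z).
  \end{equation*}
  By \eqref{eq:identities}, the $\nabla_w$ commute with each other, and
  \begin{equation*}
    [z\partial_z + E + L, \nabla_w] = (\ell(w) - 1)\nabla_w
    = [\nabla_E, \nabla_w].
  \end{equation*}
  Since $\nabla_{z\partial_z} = z\partial_z + E + L - \nabla_E$, the
  connection is flat. It has the form required in Lemma~\ref{lem:split},
  with $A = C_E(t,z) - zL$.

  Given $t \in \Omega$, let $t^0 = t - t'$. There is a polydisc $B$
  which contains $t$ and $t^0$ and has compact closure in $\Omega$. By
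  Proposition~\ref{prop:convergence}, the matrices $C_w$ and $A$ are
  holomorphic on $B \times \{|z| < \epsilon\}$ for some $\epsilon > 0$.
  The point $t^0$ lies in $H^0 \oplus H^2$ and so is semisimple, which
  gives the first assumption of Lemma~\ref{lem:split}. The second is
  Lemma~\ref{lem:parameter}. Hence the operators
  $C_w(t,0) = \sigma_w\star_t$ are simultaneously diagonalizable.
\end{proof}

\subsection{Convergence in higher genus}
\label{sec:genus}

\begin{theorem}
  \label{thm:genus}
  Let $X$ be a Hermitian symmetric space of compact type. For every
  $g \ge 1$, the series $F_g$ converges absolutely on $\Omega$.
\end{theorem}
\begin{proof}
  By Theorem~\ref{thm:main} and because $\Omega$ is contractible, the
  canonical coordinates $u_i$ and the idempotents are holomorphic on all
  of $\Omega$. So are the functions
  $\Delta_i = \eta(\partial/\partial u_i, \partial/\partial u_i)^{-1}$
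  and a choice of roots $\Delta_i^{\pm 1/2}$. Let $\Psi$ be the matrix
  with columns $\Delta_i^{1/2}\partial/\partial u_i$. Then
  $\Gamma = \Psi^{-1}\dd\Psi$ is an antisymmetric matrix of holomorphic
  one-forms.

  We use Givental's formula \cite{Gi01}, proved by Teleman \cite{Te}
  (see also \cite{CI}). On the formal neighborhood of a semisimple
  point, there are matrices $R_0 = \Id, R_1, R_2, \dotsc$ with
  \begin{equation}
    \label{eq:R}
    [\dd\mathbf u, R_{k+1}] = \dd R_k + \Gamma R_k, \qquad
    E(R_k) = -kR_k,
  \end{equation}
  where $\mathbf u = \operatorname{diag}(u_1, \dotsc, u_N)$. For
  $g \ge 2$, the potential $F_g$ is, up to a constant, a universal
  polynomial in the $\Delta_i^{\pm 1/2}$ and the entries of the $R_k$.
  Up to a constant one-form, $\dd F_1$ equals
  $\frac 1{48}\sum \dd\log\Delta_i + \frac 12\sum (R_1)_{ii}\,\dd u_i$.

  Evaluate the $(i,j)$ entry of the first equation in \eqref{eq:R} on
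  $\partial/\partial u_i$, and its diagonal entries, with $k+1$ in place
  of $k$, on $E$. This gives
  \begin{align*}
    (R_{k+1})_{ij} &= (\dd R_k + \Gamma R_k)_{ij}
    \Bigl(\frac{\partial}{\partial u_i}\Bigr) \qquad (i \neq j), \\
    (R_{k+1})_{ii} &= \frac 1{k+1} \sum_{j \neq i}
    \Gamma_{ij}(E)\,(R_{k+1})_{ji}.
  \end{align*}
  No division by $u_i - u_j$ occurs, so these formulas define
  holomorphic matrices on $\Omega$. Applying Givental's formula at the
  points of $H^0 \oplus H^2$, we obtain a holomorphic function $\Phi_g$
  on $\Omega$ whose Taylor expansion in $t'$ is $F_g$. For $g = 1$ we
  first obtain a holomorphic one-form. It is closed by the identity
  theorem, and we integrate it.

  Again by the identity theorem, $\Phi_g$ depends only on $(q,t')$. It
  is thus a holomorphic function on a connected Reinhardt domain, and
  its Laurent series converges absolutely on that domain. This series is
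  $F_g$.
\end{proof}

\section{Analytic continuation}
\label{sec:cont}

\subsection{Periods and Stokes matrices}
\label{sec:periods}

We recall some facts from \cite[Lecture~5]{Du99}; see also \cite{BJL}.
Let $M$ be a Frobenius manifold with a tame point. Its \emph{periods}
are the vector fields $\phi(t,x)$, depending on a parameter $x \in \CC$,
which in flat coordinates satisfy
\begin{equation*}
  (U - x)\,\partial_x \phi = \bigl(\mu + \tfrac 12\bigr)\phi, \qquad
  \partial_a \phi = -\partial_a \star \partial_x \phi.
\end{equation*}
They form a local system of rank $N$ on the complement of
$\{\det(U - x) = 0\}$ in $M \times \CC$, also over the caustic. The
symmetric form $(\phi,\phi') = \eta(\phi, (U - x)\phi')$ is constant.

Over a tame point, the equation in $x$ has a simple pole at each $u_i$,
with a residue of rank one and trace $-\frac 12$. Near $u_i$ there are
$N-1$ independent holomorphic solutions, and one solution
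\begin{equation}
  \label{eq:local}
  v_i = (u_i - x)^{-1/2}\bigl(f_i + O(x - u_i)\bigr), \qquad
  Uf_i = u_i f_i, \quad f_i \neq 0.
\end{equation}
Letting $x$ tend to $u_i$ gives $(v_i,v_i) = \eta(f_i,f_i) \neq 0$, and
we normalize this number to be $2$. The local monodromy is the
reflection $r_i(v) = v - (v,v_i)v_i$.

Continue the $v_i$ to a common base point along a distinguished system
of paths, that is, along simple paths which meet only at the base point.
For the system defined by a Stokes matrix $S$ with
$\det(S + S^t) \neq 0$, the Gram matrix of the $v_i$ is $S + S^t$. Any
other distinguished system, at any tame point, is reached by sign
changes and by the moves
\begin{equation}
  \label{eq:move}
  (v_i, v_{i+1}) \longmapsto (v_{i+1}, r_{i+1}v_i)
\end{equation}
and their inverses.

\begin{theorem}
  \label{thm:congruence}
  Let $M$ be a Frobenius manifold and $p$ an odd prime. Suppose that at
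  some tame point, the Stokes matrix is integral and congruent to the
  identity modulo $p$. Then every point of $M$ is semisimple.
\end{theorem}

The proof is given in Section~\ref{sec:collision}. We first apply the
theorem to Grassmannians.

\begin{theorem}
  \label{thm:prime}
  Let $n$ be a power of an odd prime $p$, and let $0 < k < n$. Let $M$
  be a Frobenius manifold in which some nonempty open subset is
  isomorphic to an open subset of the quantum cohomology of $\Gr(k,n)$.
  Then every point of $M$ is semisimple.
\end{theorem}
\begin{proof}
  Define $h_j$ by $\sum h_j y^j = (1-y)^{-n}$, with $h_j = 0$ for
  $j < 0$. Up to reordering, signs, transposition, inversion and the
  moves \eqref{eq:move}, the Stokes matrix of $\Gr(k,n)$ is the Gram
  matrix of Kapranov's exceptional collection, which is the $k$th
  exterior power of $(h_{j-i})_{1 \le i,j \le n}$ \cite{Ue, GGI, CDG18}.
  We have $(1-y)^{-n} \equiv (1 - y^n)^{-1}$ modulo $p$, so this matrix
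  is congruent to the identity. All the listed operations preserve the
  congruence, and Theorem~\ref{thm:congruence} applies.
\end{proof}

\subsection{Colliding canonical coordinates}
\label{sec:collision}

Let $D$ be a disc around $0$ with coordinate $s$, and let $B$ be a disc
with coordinate $x$. Let $u_1, \dotsc, u_k$ be holomorphic functions on
$D$, with values in a smaller disc concentric with $B$. We assume that
they are pairwise distinct for $s \neq 0$ and are all equal to the
center of $B$ for $s = 0$. Let $\mathcal Y$ be the complement of their
graphs in $D \times B$.

The group $\pi_1(\mathcal Y)$ is generated by the loops in one fiber
$s = s_0 \neq 0$. Indeed, $\mathcal Y$ is a fiber bundle over
$s \neq 0$, and a constant section near $\partial B$ extends over all
of $D$.

The following lemma is analogous to a consequence of A'Campo's theorem
\cite{AC}, that among isolated singularities only the node has monodromy
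which is unipotent up to sign.

\begin{lemma}
  \label{lem:orthogonal}
  Let $V$ be a local system on $\mathcal Y$ with a flat symmetric form.
  Assume that a distinguished system of loops in a fiber acts by the
  reflections $r_i$ in a basis $v_1, \dotsc, v_k$ with $(v_i,v_i) = 2$.
  Let $c = r_1 \dotsm r_k$ be the monodromy along a circle close to
  $\partial B$. If $-c$ is unipotent, then the $v_i$ are pairwise
  orthogonal.
\end{lemma}
\begin{proof}
  Neither the assumptions nor the conclusion depend on the distinguished
  system or on the fiber. The form is nondegenerate, because its radical
  is fixed by $c$. For a set $I$ of indices, let $V_I$ be the span of
  the corresponding $v_i$, and let $c_I$ be the ordered product of the
  corresponding $r_i$. Linear independence of the $v_i$ gives
  $\ker(c_I - 1) = V_I^\perp$. Since $(c_I - 1)V \subset V_I$, a
  dimension count then gives $(c_I - 1)V = V_I$.

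  We use induction on $k$, and may assume that $k \ge 2$. After
  translating $x$ by $u_1(s)$ and shrinking the discs, we have
  $u_1 = 0$. Let $a \ge 1$ be the smallest order of vanishing of the
  $u_i$, and let $b_i$ be the value of $u_i/s^a$ at $s = 0$. The sets
  \begin{equation*}
    I = \{i : b_i = 0\}, \qquad J = \{i : b_i \neq 0\}
  \end{equation*}
  are both nonempty. Choose $R_1, R_2$ with $0 < R_1 < |b_j| < R_2$ for
  $j \in J$. Let $\Sigma$ be the annulus $R_1 \le |y| \le R_2$ with
  small discs around these $b_j$ removed. For small $s_0 > 0$, the map
  $(s,y) \mapsto (s, s^a y)$ sends
  $\{0 < |s| \le s_0\} \times \Sigma$ into $\mathcal Y$.

  Join $R_2$ to the circle $|y| = R_1$ by a simple arc in $\Sigma$. In
  the fiber over $s_0$, choose a distinguished system in which the paths
  to the points indexed by $I$ follow this arc and come first. Then
  $c = c_I c_J$, and $c_I$ is the monodromy along a loop in
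  $\{s_0\} \times \Sigma$. That loop commutes with
  $\{|s| = s_0\} \times \{R_2\}$, whose image in $\mathcal Y$ is
  \begin{equation*}
    \vartheta \longmapsto
    (s_0 e^{i\vartheta}, R_2 s_0^a e^{ia\vartheta}).
  \end{equation*}
  This image lies in the solid torus
  $\{|s| \le s_0\} \times \{|x| = R_2 s_0^a\} \subset \mathcal Y$, so
  its monodromy is $c^a$. Hence $c^a$ commutes with $c_I$.

  As $-c$ is unipotent, $c$ is a polynomial in $c^a$. So $c$, and
  therefore $c_J$, commutes with $c_I$. In particular $c_J$ preserves
  $V_I = (c_I - 1)V$. It follows that
  \begin{equation*}
    (c_J - 1)V_I \subset V_I \cap V_J = 0,
  \end{equation*}
  that is, $V_I \subset V_J^\perp$.

  Thus $V = V_I \oplus V_J$ as local systems. The summand $V_I$ has
  trivial monodromy around the graphs indexed by $J$ and extends across
  them, and $c_I$ agrees with $c$ on it. The same holds with $I$ and $J$
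  exchanged. The induction hypothesis applies to both summands.
\end{proof}

We also need the following result. An endomorphism is called
quasi-unipotent if its eigenvalues are roots of unity.

\begin{theorem}[Kashiwara {\cite[Theorem~3.1]{Ka}}]
  \label{thm:kashiwara}
  Let $V$ be a local system on the complement of a hypersurface in a
  complex manifold. Suppose that its local monodromy at a general point
  of each component of the hypersurface is quasi-unipotent. Then so is
  its monodromy along any holomorphic disc which meets the hypersurface
  only at the origin.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:congruence}]
  The matrix $S + S^t$ is integral and congruent to $2\Id$ modulo $p$.
  By \eqref{eq:move}, the same is true for the Gram matrix of every
  distinguished system at every tame point. In particular, the $v_i$
  always form a basis.

  Let $t \in M$. Choose a holomorphic map $D \to M$ which sends $0$ to
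  $t$ and all other points to tame points. After shrinking $D$ and
  substituting a power of $s$ for $s$, the eigenvalues $u_i(s)$ are
  holomorphic. Consider one eigenvalue of $U(t)$, and a small disc $B$
  around it. Let $u_1, \dotsc, u_k$ be the eigenvalues tending to it.
  For small $D$, the periods pull back to a local system on the space
  $\mathcal Y$ above. We choose a distinguished system whose first $k$
  paths lie in $B$. Then $v_1, \dotsc, v_k$ span a local subsystem $V$.

  The monodromy of $V$ around each graph has order two. Applying
  Theorem~\ref{thm:kashiwara} to the disc $\{0\} \times B$, we see that
  $c = r_1 \dotsm r_k$ is quasi-unipotent. On the other hand, $r_i$ is
  an integral matrix which, modulo $p$, only changes the sign of $v_i$.
  So $-c \equiv \Id$ modulo $p$. We now use the familiar argument of
  Minkowski and Serre. For an eigenvalue $\zeta$ of $-c$, the number
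  $(\zeta - 1)/p$ is an algebraic integer all of whose conjugates have
  absolute value at most $2/p < 1$. Hence $\zeta = 1$. By
  Lemma~\ref{lem:orthogonal}, the vectors $v_1, \dotsc, v_k$ are
  pairwise orthogonal.

  It follows that $g_i = (u_i - x)^{1/2} v_i$ is single-valued on
  $\mathcal Y$. For fixed $s \neq 0$ it extends holomorphically to $B$.
  At $u_i$ this is \eqref{eq:local}, and at the other $u_j$ it holds
  because $r_j v_i = v_i$. Cauchy's integral formula along a circle
  close to $\partial B$ now extends $g_i$ holomorphically to
  $D \times B$. Therefore the eigenvector $f_i(s) = g_i(s,u_i(s))$ is
  holomorphic at $s = 0$.

  Doing this for each eigenvalue of $U(t)$, we obtain holomorphic
  vectors $f_1(s), \dotsc, f_N(s)$. For $s \neq 0$ they satisfy
  $\eta(f_i,f_j) = 2\delta_{ij}$ and are common eigenvectors of all
  operators of multiplication. Both properties persist at $s = 0$. So
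  the $f_i(0)$ are a basis of common eigenvectors, and $t$ is
  semisimple.
\end{proof}

\subsection{Examples}

\begin{example}
  Theorem~\ref{thm:main} does not extend to all homogeneous spaces, even
  if the small quantum cohomology is generically semisimple. For the
  variety of complete flags in $\CC^3$, this ring is the quotient of
  $\CC[x_1,x_2,x_3]$ by the relations \cite{GK}
  \begin{gather*}
    x_1 + x_2 + x_3, \qquad x_1x_2 + x_1x_3 + x_2x_3 + q_1 + q_2, \\
    x_1x_2x_3 + q_1x_3 + q_2x_1.
  \end{gather*}
  If $q_1 + q_2 = 0$, the origin is a solution at which the second
  relation has vanishing differential. The ring is then not reduced.
\end{example}

\begin{example}
  Theorem~\ref{thm:congruence} is false for $p = 2$. The Hurwitz space
  of genus one double covers of $\PP^1$ branched at infinity has a
  potential of the form
  \begin{equation*}
    \tfrac 12 t_1^2 t_3 + \tfrac 12 t_1 t_2^2
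    - \tfrac 1{16} t_2^4\, \gamma(t_3),
  \end{equation*}
  where $\gamma$ solves the Chazy equation \cite{Du96}. The entries of
  its Stokes matrix above the diagonal are $\pm 2$ \cite{Sh}. The
  potential extends to $t_2 = 0$, where the tangent algebra is
  $\CC[y]/(y^3)$.
\end{example}

\end{document}
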